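\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{CoC}{Corollary C}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\Pp}{{\bf P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\BB}{{\cal B}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\KK}{{\cal K}}
\newcommand{\LL}{{\cal L}}
\newcommand{\RR}{{\cal R}}
\newcommand{\VV}{{\cal V}}
\newcommand{\YY}{{\cal Y}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\let\phi=\varphi
\let\epsilon=\varepsilon

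\begin{document}
\title{\bf Uniqueness and Non-Uniqueness of Invariant Measures for Stochastic
Ginzburg--Landau Equations in Infinite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study the complex Ginzburg--Landau equation on $\R^d$, driven by an
additive forcing which is white in time and smooth and homogeneous in space.
Rougemont constructed invariant measures for this equation and left their
uniqueness open. We show that the answer depends on the forcing. If its
amplitude is large, the invariant measure is unique and attracts all initial
data exponentially fast. This holds in every dimension, and also when the
unforced equation is Benjamin--Feir unstable. On the other hand, for $d\ge2$
there is an open set of coefficients and of Gaussian forcings of finite
range, including nondegenerate ones, for which there are at least two
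homogeneous invariant measures. The equation therefore has a phase transition
in the amplitude of the noise. The unforced equation is isotropic and has no
isolated stable state: the two phases, and the mechanism which protects them,
are both created by the noise.
\end{abstract}

\section{Introduction}

On a bounded domain, a randomly forced dissipative equation usually has a
single invariant measure, provided the forcing reaches enough modes. For the
Ginzburg--Landau equation see \cite{EH2,HM}. On an unbounded domain with
homogeneous forcing, the equation is closer to a model of statistical
mechanics, and counting invariant measures amounts to counting phases.

Rougemont \cite{Ro} constructed stationary and homogeneous measures for the
complex Ginzburg--Landau equation in infinite volume and defined their entropy
per unit volume (see also Eckmann and Hairer \cite{EH1}). He pointed out that
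uniqueness remained open. The usual tools do not apply. A positive density of
modes is unstable, the energy input is infinite, and there is no Gibbs measure
to compare with.

We prove that uniqueness holds for strong forcing and fails in general. The
first statement rests on an occupation time estimate: a strongly forced
solution spends little time near zero, and away from zero the nonlinearity is
contracting.

For the second statement we use a forcing with two scales. Its short waves
push along one direction of the complex plane. On average they act as a
parametric forcing, which replaces the circle of homogeneous states by two
stable points. Its long waves are weak, and their spectral density is not an
even function of the wave vector. Together with the nonlinear frequency shift,
they make the wall between the two states drift, at a speed which has a third
harmonic as a function of the direction. Each state then invades the other
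along three directions whose sum is zero, so that a droplet of either state is
squeezed out in a time proportional to its diameter. This is the property
which makes Toom's cellular automaton \cite{To} non-ergodic.

The model is set up in Section~\ref{model} and the results are stated in
Section~\ref{summary}. Uniqueness is proved in Section~\ref{strong}.
Section~\ref{averaged} studies the averaged equation, Section~\ref{fronts} the
motion of its walls under weak noise, and Section~\ref{two} constructs the two
measures. Two lemmas are proved in Sections~\ref{drift-proof}
and~\ref{toom-proof}.

We close with some comments on earlier work. Uniqueness on unbounded domains
is known for damped equations with localised forcing \cite{NZ}, for convex or
strictly dissipative nonlinearities \cite{Fu,SZZ}, and for the reversible
$\Phi^4$ dynamics at high temperature \cite{BDW,DHYZ}. The closest to our
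Theorem~A is \cite{DHYZ}, which also obtains contraction in the mean from
bounds that are uniform in the initial data. The examples of non-uniqueness
that we know in the literature come from Gibbs measures \cite{GJS,CGW} or from
a multiplicative noise with an absorbing state \cite{KKMS}. The relevance of
Toom's mechanism to non-equilibrium and continuous systems was argued in
\cite{BG,HJG}. Several other ideas are borrowed: that fast additive noise
changes the linear part of an equation \cite{BHP,HRW}, the walls of the
parametrically forced equation \cite{CLHL}, noise-induced corrections to front
speeds \cite{HH}, the barriers of Fife and McLeod \cite{FM}, and the
renormalisation proofs of Toom's theorem \cite{GR,BrG}.

\section{Model and Definitions}\label{model}

Let $N(u)=|u|^{2q}u$. The equation is
\begin{equation}\label{theeq}
\mathrm{d}u=\bigl((1+\ii\alpha)\Delta u+u-(1+\ii\beta)N(u)\bigr)\dd t+A\dd W~,
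\qquad x\in\R^d~,\quad u(t,x)\in\C~,
\end{equation}
where $A>0$ is the amplitude and $\mathrm{d}W=\sum_j\xi_j(t,x)\dd w_j(t)$. The
$w_j$ are finitely or countably many independent real Brownian motions, and
the $\xi_j$ are complex and predictable.

\begin{Hypothesis}\label{H1}
We have $d\ge1$, $q>0$, $\alpha\in\R$ and $|\beta|<\sqrt{2q+1}/q$.
\end{Hypothesis}

\begin{Hypothesis}\label{H2}
For each $k\ge0$, the sum $\sum_j|\nabla^k\xi_j|^2$ is bounded by a constant.
For each $\theta>0$ there is a $c_\theta>0$ such that, almost surely, for all
$t$ and all unit cubes $Q$, the set $\{x\in Q:\sum_j|\xi_j(t,x)|^2<c_\theta\}$
has measure at most $\theta$.
\end{Hypothesis}

\noindent{\bf Remark.} Hypothesis~\ref{H1} covers the range of parameters of
\cite{Ro}, except for the endpoint in $\beta$. The forcing
$\xi(x+y(t))\dd w(t)$ of \cite{Ro} satisfies Hypothesis~\ref{H2} if $\xi$ is,
for instance, a non-zero trigonometric polynomial. Indeed the hull of $\xi$ is
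then a compact set of non-zero analytic functions.
\medskip

A \emph{Gaussian forcing} is a non-zero process
\begin{equation*}
W=\sum_{j=1}^Jg_j\star B_j~,\qquad g_j\in C_c^\infty(\R^d,\C)~,
\end{equation*}
where the $B_j$ are independent real cylindrical Wiener processes on
$L^2(\R^d)$. It is homogeneous, has finite range, and satisfies
Hypothesis~\ref{H2}. We call it \emph{nondegenerate} if the $2\times2$
spectral density matrix of $(\Re W,\Im W)$ is positive definite at every wave
vector.

We use the weights
\[
\phi(x)=(1+|x|^2)^{-d}~,\qquad\phi_y(x)=\exp\bigl(-\sqrt{1+|x-y|^2}\bigr)~,
\]
and the phase space $H=L^2(\phi\dd x)$. Hypothesis~\ref{H1} makes the
nonlinearity monotone, as in \cite{GV}:
\begin{equation}\label{mono}
\Re\bigl[(1+\ii\beta)\,\overline r\,N'(v)r\bigr]
\ge\bigl(q+1-q\sqrt{1+\beta^2}\bigr)|v|^{2q}|r|^2~,
\end{equation}
and the constant on the right is positive. The theory of monotone equations
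\cite[Chapter 2]{Li}, applied pathwise to $u-AW$, gives a unique solution for
each $u_0\in H$. It is continuous in $H$, and locally in time it belongs to
$L^2_tH^1_x\cap L^{2q+2}_{t,x}$ with weight $\phi$.

Let $\psi$ be $\phi$ or one of the $\phi_y$, so that $|\nabla\psi|\le C\psi$.
It\^o's formula gives
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\E\int\psi|u|^2
+\E\int\psi\bigl(|\nabla u|^2+|u|^{2q+2}\bigr)\le C(1+A^2)~.
\end{equation}
Let $r=u-u'$ be the difference of two solutions with the same forcing. By
\eqref{mono} and the bound $\int_0^1|u-\theta r|^{2q}\dd\theta\ge c|u|^{2q}$,
we have pathwise
\begin{equation}\label{diff}
\frac{\mathrm d}{\mathrm dt}\int\psi|r|^2
\le\int\psi\bigl(C|r|^2-|\nabla r|^2-c|u|^{2q}|r|^2\bigr)~.
\end{equation}
The constants do not depend on $A$, on $y$ or on the initial data.

For a Gaussian forcing, \eqref{diff} shows that \eqref{theeq} defines a Feller
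semi-group on $H$. Suppose that $u_0$ is constant. The law of $u_t$ is then
\emph{homogeneous}, that is, invariant under translations. By \eqref{energy},
the time averages of these laws have bounded second moments in
$H^1(\phi^{3/4}\dd x)$, which is compactly embedded in $H$. They therefore have
limit points, and each limit point is a homogeneous invariant measure.

\medskip\noindent{\bf Notations.} The letters $c,C$ denote positive constants
which may change from line to line. Derivatives of maps on $\C$ are taken in
the real sense. The space $C_b^k$ consists of functions with $k$ bounded
continuous derivatives.

\section{Summary of Results}\label{summary}

\begin{ThA}
Assume Hypotheses~\ref{H1} and~\ref{H2}. There is an $A_0$ such that, for
$A\ge A_0$, any two solutions of \eqref{theeq} with the same forcing satisfy
\[
\E\|u_t-u'_t\|_H^2\le CA^2e^{-t}~,\qquad t\ge1~,
\]
with $C$ independent of the initial data. For a Gaussian forcing there is
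exactly one invariant probability measure on $H$. It is homogeneous, and the
law of every solution converges to it exponentially fast in the quadratic
Wasserstein distance.
\end{ThA}

No nondegeneracy is needed here, and one Brownian motion is enough. The
theorem also shows that solutions started in the remote past converge, so the
stationary solution is a function of the past of the noise. The next result
shows that the condition on $A$ cannot be removed.

\begin{ThB}
Let $d\ge2$, $q=1$ and $0<|\beta|<\frac12$. There are a nondegenerate Gaussian
forcing, with kernels $g=(g_1,\dots,g_9)$, and a real test function $\rho$ such
that \eqref{theeq} with $\alpha=0$ and $A=1$ has two homogeneous invariant
measures $\mu_\pm$, exchanged by $u\mapsto-u$, with
\[
\mu_\pm\Bigl\{u~:~\pm\,\Re\!\int\rho\,u>0\Bigr\}\ge\frac9{10}~.
\]
The same holds for all $(\alpha',\beta',g')$ in a neighbourhood of
$(0,\beta,g)$. Here the kernels are supported in a fixed ball and carry the
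$C^\infty$ topology.
\end{ThB}

\begin{CoC}
For the coefficients and forcings of Theorem~B, there are at least two
invariant measures for all $A$ near $1$, and exactly one for all large $A$.
\end{CoC}

\noindent{\bf Remark.} The forcing in Theorem~B involves infinitely many
Brownian motions, unlike the example in \cite{Ro}. Its law is invariant under
$W\mapsto-W$, but not under all rotations of the phase or of space. We do not
decide what happens at small amplitude, nor whether uniqueness can fail for a
nondegenerate Gaussian forcing which has all these symmetries, or on the line.

\section{Strong Forcing}\label{strong}

We prove Theorem~A. Throughout, $A\ge1$, and the constants are independent of
$A$, of the initial data and of the unit cube $Q$.

\medskip\noindent{\bf Bounds on the drift.} By \eqref{energy} and Jensen's
inequality,
\begin{equation}\label{down}
\E\int\psi|u_t|^2\le C\bigl(A^2+t^{-1/q}\bigr)~,\qquad
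\E\int_{1/8}^1\!\int\psi\bigl(|\nabla u|^2+|u|^{2q+2}\bigr)\le CA^2~.
\end{equation}
Choose $t_0\in[\frac18,\frac14]$ with $\E\int\psi|\nabla u_{t_0}|^2\le CA^2$.
For $|h|\le1$, the difference $r=u(\cdot+h)-u$ satisfies \eqref{diff} in the
mean, with an additional It\^o term of size $CA^2|h|^2$. We integrate from
$t_0$, divide by $|h|^2$ and let $h\to0$. This gives
$\E\int_{1/4}^1\int\psi|\nabla^2u|^2\le CA^2$. Hence the drift $D$ in
\eqref{theeq} satisfies
\begin{equation}\label{driftbound}
\E\int_{1/4}^1\!\int_Q|D|\le CA^{2-1/(q+1)}~.
\end{equation}

\noindent{\bf Occupation times.} For almost every $x$, the process $u(\cdot,x)$
is an It\^o process on $[\frac14,1]$. Fix $R,\theta>0$ and apply It\^o's formula
to $f(u)=(R^2+|u|^2)^{1/2}$. This function is convex and $1$-Lipschitz, and its
Hessian is at least $1/(3R)$ where $|u|\le R$. Integrating over $Q$ we get
\[
\frac{c_\theta A^2}{6R}\,\E\int_{1/4}^1
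\Bigl|\Bigl\{x\in Q:|u|\le R,\ \sum_j|\xi_j|^2\ge c_\theta\Bigr\}\Bigr|\dd t
\le\E\int_Q|u_1|+\E\int_{1/4}^1\!\int_Q|D|~.
\]
Call $Q$ \emph{weak} at time $t$ if $|\{x\in Q:|u(t,x)|\le R\}|>2\theta$. By
Hypothesis~\ref{H2}, \eqref{down} and \eqref{driftbound},
\begin{equation}\label{weak}
\int_{1/4}^1\Pp(Q\hbox{ is weak at time }t)\dd t\le C(R,\theta)A^{-1/(q+1)}~.
\end{equation}

\noindent{\bf Contraction.} Let $r=u-u'$. If $Q$ is not weak, H\"older's
inequality and the embedding $H^1(Q)\subset L^{2+2/d}(Q)$ give
\[
\int_Q|r|^2\le R^{-2q}\int_Q|u|^{2q}|r|^2
+C\theta^{1/(d+1)}\int_Q\bigl(|\nabla r|^2+|r|^2\bigr)~.
\]
Given $\Lambda$, we can thus choose $R$ and $\theta$ so that
$\int_Q\phi(|\nabla r|^2+c|u|^{2q}|r|^2)\ge\Lambda\int_Q\phi|r|^2$ on every cube
which is not weak. Tile $\R^d$ by unit cubes, with centres $y_Q$. Then
\eqref{diff} gives
\[
\frac{\mathrm d}{\mathrm dt}\|r\|_H^2\le(C-\Lambda)\|r\|_H^2
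+\Lambda\sum_{Q\ \mathrm{weak}}\int_Q\phi|r|^2~.
\]
For $t\le1$, inequality \eqref{diff} with $\psi=\phi_{y_Q}$ bounds
$\int_Q\phi|r_t|^2$ by the non-random quantity
$C\phi(y_Q)\int\phi_{y_Q}|r_0|^2$. Moreover
$\sum_Q\phi(y_Q)\phi_{y_Q}\le C\phi$. Using \eqref{weak}, we obtain
\[
\E\|r_1\|_H^2\le\bigl(Ce^{-3\Lambda/4}
+\Lambda\,C(R,\theta)A^{-1/(q+1)}\bigr)\|r_0\|_H^2~.
\]
We choose first $\Lambda$ and then $A_0$ so that the bracket is at most
$e^{-1}$. The same estimate holds on $[n,n+1]$, conditionally on the past at
time $n$. Since $\E\|r_1\|_H^2\le CA^2$ by \eqref{down}, the first claim of
Theorem~A follows. For a Gaussian forcing, a homogeneous invariant measure
exists by Section~\ref{model}. Taking it as the law of $u_0'$ proves the other
claims.\qed

\section{The Averaged Equation}\label{averaged}

From now on $d\ge2$, $q=1$, and $\beta$ is fixed with $0<|\beta|<\frac12$. Let
$m$ be a large parameter and set
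\[
s=\sqrt{1-3\beta^2}~,\qquad\kappa=\frac{2\beta}s~,\qquad\lambda=1+(2-s)m~,
\qquad p=-m\,\frac{s+2\ii\beta}{1+\ii\beta}~.
\]
Then $|p|=m$. Also $s\ge1-2\beta^2>\frac12$, so that $0<\beta\kappa<1$. It is
enough to prove Theorem~B for the equation
\begin{equation}\label{scaled}
\mathrm{d}u=\bigl((1+\ii\alpha)\Delta u+\lambda u-(1+\ii\beta')N(u)\bigr)\dd t
+\mathrm{d}W~.
\end{equation}
Indeed $\lambda^{-1/2}u(t/\lambda,x/\sqrt\lambda)$ solves \eqref{theeq}, and this
scaling preserves $H$ and the class of Gaussian forcings.

We shall write $u=v+z$, where $z$ oscillates rapidly and $z$, $|z|^2$, $z^2$,
$|z|^2z$ have averages $0$, $m$, $p$, $0$. Since
\begin{equation}\label{expand}
N(v+z)=N(v)+2|v|^2z+v^2\overline z+2v|z|^2+\overline vz^2+|z|^2z~,
\end{equation}
the averaged reaction term is
\[
F(v)=\lambda v-(1+\ii\beta)\bigl(N(v)+2mv+p\overline v\bigr)~.
\]
Its linear part maps $v_1+\ii v_2$ to $v_1+4m\beta v_2-\ii\Gamma v_2$, where
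$\Gamma=2sm-1$. In the coordinates $a=\Re v+\kappa\,\Im v$ and
$b=\sqrt{1+\kappa^2}\,\Im v$ we find
\begin{equation}\label{coord}
F=\bigl(a-N_a,\,-\Gamma b-N_b\bigr)~,\qquad
\begin{aligned}
N_a&=|v|^2\bigl((1+\beta\kappa)a-\beta\sqrt{1+\kappa^2}\,b\bigr)~,\\
N_b&=|v|^2\bigl(\beta\sqrt{1+\kappa^2}\,a+(1-\beta\kappa)b\bigr)~.
\end{aligned}
\end{equation}
Only $\Gamma$ depends on $m$. We set $a_0=(1+\beta\kappa)^{-1/2}$, which lies
between $2^{-1/2}$ and $1$.

We order $\C$ by writing $v\succeq0$ if $a+b\ge0$ and $a-b\ge0$. Let $\e$ be the
point $(a,b)=(1,0)$, that is, the complex number $1$, and let
$\|v\|=|a|+|b|$. Thus $\|v\|\le r$ means $-r\e\preceq v\preceq r\e$. In the
coordinates $a\pm b$, the off-diagonal entries of $F'(v)$ are
$\frac12(1+\Gamma)+O(|v|^2)$. For large $m$ they are positive on the ball
$\|v\|\le4$. On this ball the system is therefore cooperative, and the
comparison principle \cite[Chapter 3]{PW} applies.

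\begin{Lemma}\label{wall}
For all large $m$ there is an odd solution $U$ of $U''+F(U)=0$ with the
following properties.
\begin{enumerate}
\item[(i)] $U=U_0+O(1/m)$ in every $C_b^k$, where $U_0(y)=a_0\tanh(y/\sqrt2)$.
Moreover $U'\succeq0$, and $v_+=U(+\infty)$ is a zero of $F$.
\item[(ii)] There are $\eta\in(0,\frac18]$ and $C_0$, independent of $m$, such
that
\[
F'(U-\theta\e)\,\e\preceq-\tfrac14\e+C_0U'\qquad\hbox{for }0\le\theta\le8\eta~.
\]
\item[(iii)] For each $G\in C_b^0(\R,\C)$ there is a unique real number
$\VV(G)$ such that
\[
w''+F'(U)w+G=\VV(G)\,U'
\]
has a solution $w\in C_b^2$. The linear functional $\VV$ is invariant under
$y\mapsto-y$. As $m\to\infty$ it converges in norm to
$\VV_0(G)=\int U_0'\,a(G)\big/\int(U_0')^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The equation for $U$ reads
\[
a''+a-N_a=0~,\qquad b=-(\Gamma-\partial_y^2)^{-1}N_b~,
\]
and the resolvent has norm at most $1/\Gamma$ on each $C_b^k$. If the resolvent
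is replaced by zero, then $(U_0,0)$ is a solution. The operator
$L_0=\partial_y^2+1-3\tanh^2(y/\sqrt2)$ from $C_b^2$ to $C_b^0$ has kernel
spanned by the even function $U_0'$, and its range is the annihilator of
$U_0'$. So it is invertible on odd functions. The contraction principle gives
an odd solution $U=U_0+O(1/m)$, and differentiating the two equations gives the
same estimate for all derivatives.

The vector $F'(v)\e$ does not depend on $m$. At $v=\pm a_0$ its coordinates are
$(-2,-3b_0)$, where
\[
|b_0|=\frac{|\beta|\sqrt{1+\kappa^2}}{1+\beta\kappa}
=\frac{|\beta|\sqrt{1+\beta^2}}{s+2\beta^2}\le\frac{\sqrt5}4<\frac7{12}~.
\]
Hence $F'(v)\e\preceq-\frac14\e$ for $v$ near $\pm a_0$. We choose $\eta$ and
$y_0$ so that this applies to $v=U(y)-\theta\e$ whenever $|y|\ge y_0$,
$0\le\theta\le8\eta$ and $m$ is large. On $[-y_0,y_0]$ we have $U'\succeq c\e$
with $c$ independent of $m$. The maximum principle for the bounded solution
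$U'$ of $w''+F'(U)w=0$ gives $U'\succeq0$ on the two remaining half-lines. This
proves (i) and (ii).

For (iii) we add the condition $a(w(0))=0$, which can always be met by adding a
multiple of $U'$. We write the $b$-component of the equation with the
resolvent, as above. The resulting linear system for $(w,\VV)$ is an $O(1/m)$
perturbation of
\[
b(w)=0~,\qquad L_0\,a(w)+a(G)=\VV\,U_0'~,\qquad a(w(0))=0~.
\]
This system is uniquely solvable, with $\VV=\VV_0(G)$. The invariance of $\VV$
follows from uniqueness, because $F'(U)$ and $U'$ are even.
\end{proof}

We next consider solutions in a space-time cylinder, with no initial or
boundary condition. An \emph{input} is a continuous function $Y$ of $t$ with
values in $C^2$. We say that $v$ solves the \emph{averaged equation} with input
$Y$ if it is locally in $L^2_tH^1_x\cap L^4_{t,x}$ and, in the sense of
distributions,
\begin{equation}\label{aver}
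\partial_t(v-Y)=\Delta v+F(v)~.
\end{equation}
This is the case $\alpha=0$, $\beta'=\beta$, $(z_1,z_2,z_3,f)=(0,m,p,0)$ of
\begin{equation}\label{pert}
\begin{split}
\partial_t(v-Y)={}&(1+\ii\alpha)\Delta v+\lambda v+f\\
&-(1+\ii\beta')\bigl(N(v)+2|v|^2z_1+v^2\overline z_1+2vz_2+\overline vz_3\bigr)~.
\end{split}
\end{equation}

\begin{Lemma}\label{local}
Consider solutions of \eqref{pert} in a fixed cylinder, with
$|\alpha|,|\beta'|\le1$, with $Y$ bounded in $C^0_tC^2_x$, and with
$z_1,z_2,z_3,f$ bounded in $L^4$. On each compact subset of the cylinder they
are uniformly bounded in $L^2_tH^1_x\cap L^4_{t,x}$. For solutions of
\eqref{aver}, $v-Y$ is also uniformly bounded there in $W^{1,2}_r$ (one time
derivative and two space derivatives in $L^r$), for every $r<\infty$.
\end{Lemma}

\begin{proof}
Let $w=v-Y$ and test the equation with $\chi^4\overline w$, where $\chi$ is a
space-time cutoff. This produces the terms $-\int\chi^4|\nabla w|^2$ and
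$-\int\chi^4|w|^4$. The terms containing derivatives of $\chi$ are at most
$\frac12\int\chi^4|\nabla w|^2+C\int\chi^2|w|^2$. By Young's inequality,
$C\int\chi^2|w|^2$ and all remaining terms are at most
$\frac12\int\chi^4|w|^4+C$.

For \eqref{aver} we have $(\partial_t-\Delta)|w|^2\le C$. So $w$ is locally
bounded by the mean value inequality, and interior parabolic estimates give the
last claim.
\end{proof}

\begin{Lemma}\label{trap}
For each large $m$ there are $r_*,\delta_*>0$ and an even mollifier $\rho\ge0$,
supported in the unit ball, with the following property. Suppose that $v$
solves \eqref{aver} for $|t-t_0|<r_*$, $|x-x_0|<r_*$, and that
$\|Y(t)-Y(t_0)\|_{C^2}\le\delta_*$ there. Then, at $(t_0,x_0)$,
\begin{equation}\label{trapped}
-v_+-\eta\e\preceq v\preceq v_++\eta\e~,\qquad\|v-\rho\star v\|\le\eta~.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $Y(t_0)=0$. Lemma~\ref{local} bounds $\nabla v$ near $(t_0,x_0)$,
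which gives the second inequality if $\rho$ has small support.

Suppose that the first fails along a sequence with $r_*\to\infty$ and
$\delta_*\to0$. By Lemma~\ref{local}, a subsequence converges locally uniformly
to a bounded solution of $\partial_tv=\Delta v+F(v)$ on $\R\times\R^d$. By
\eqref{coord},
\[
aN_a+bN_b=|v|^2\bigl((1+\beta\kappa)a^2+(1-\beta\kappa)b^2\bigr)~.
\]
Hence $E=a^2+b^2$ satisfies $(\partial_t-\Delta)E\le2E-cE^2$, with $c$
independent of $m$. Comparison with ordinary differential equations started in
the remote past gives first $E\le2/c$, then $|b|\le C/\Gamma$, and finally
$|a|\le a_0+C/\Gamma$. Since $v_+=a_0+O(1/m)$, the limit satisfies the first
part of \eqref{trapped} strictly if $m$ is large. This is a contradiction.
\end{proof}

\section{Walls Driven by Weak Noise}\label{fronts}

Let $\nu_1,\nu_2,\nu_3$ be unit vectors in the $(x_1,x_2)$-plane with sum zero.
Let $\tau_j$ be $\nu_j$ turned by a right angle in this plane. The weak part of
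the forcing is a multiple of
\[
W^\circ=\sum_{l=1}^3\chi_l\star(B_{2l-1}+\ii B_{2l})~,\qquad
\chi_l\in C_c^\infty(\R^d,\C)~.
\]
We define it for all real times, with $W^\circ(0)=0$. To write its covariance,
we regard $v$ as the vector $(\Re v,\Im v)\in\R^2$ and extend real linear and
bilinear maps to $\C^2$. With $\zeta=(1,-\ii)\in\C^2$ and
$S=(2\pi)^{-d}\sum_l|\widehat\chi_l|^2$,
\[
\E\,W^\circ(1,x)\otimes W^\circ(1,x')
=\Re\int S(k)\,\zeta e^{\ii k\cdot x}\otimes
\overline{\zeta e^{\ii k\cdot x'}}\dd k~.
\]

Fix $j$, write $\nu=\nu_j$, $\tau=\tau_j$, $y=x\cdot\nu$, and let
$\LL=\Delta+F'(U(y))$. By Lemma~\ref{wall}(ii), the bounded function
$e^{-t/4}\e+4C_0(1-e^{-t/4})U'$ is a supersolution of $\partial_tw=\LL w$. So
$e^{t\LL}$ is bounded on $C_b^0$, uniformly in $t\ge0$. By parabolic regularity
the same is true on every $C_b^n$. Let
$X_k(t,\cdot)=e^{t\LL}(\zeta e^{\ii k\cdot x})$. As the coefficients of $\LL$
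depend on $y$ only,
\begin{equation}\label{Xk}
\|X_k(t)\|_{C_b^n}\le C_n(1+|k|)^n\,e^{-(k\cdot\tau)^2t}~.
\end{equation}
The mean force exerted by the noise on the wall, at second order, is
\[
G_\nu(y)=\frac12\int S(k)\int_0^\infty
F''(U)\bigl[X_k,\overline{X_k}\bigr]\dd t\dd k~.
\]

\begin{Lemma}\label{drift}
If $m$ is large, the $\chi_l$ can be chosen so that
\begin{equation}\label{Sbound}
S(k)\le C_n(k\cdot\tau_j)^2(1+|k|)^{-n}\qquad\hbox{for all $j$ and $n$}~,
\end{equation}
and $\VV(G_{\nu_1})=\VV(G_{\nu_2})=\VV(G_{\nu_3})>0$.
\end{Lemma}

The proof is given in Section~\ref{drift-proof}. We now fix $m$ and the
$\chi_l$. We choose $\delta_0>0$ so small that $V_1=\VV(G_\nu-\delta_0\e)$ is
positive, and we take $w_0\in C_b^2$ with
\begin{equation}\label{w0}
\LL w_0+G_\nu-\delta_0\e=V_1U'~.
\end{equation}
For a small amplitude $\sigma$, define
\[
V=\sigma^2V_1~,\qquad L=\sigma^{-1}~,\qquad T=5dL/V~,\qquad
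K=\lceil\sigma^{-3}\rceil~.
\]
For $i\in\Z^d$, let $Q_i=L(i+[-\frac12,\frac12]^d)$. Let $D_j$ be the union of the
$Q_i$ with $|i|\le K$ and $i\cdot\nu_j\ge1$. Finally, let
$\DD=(-T,3T)\times\{|x|<2KL\}$.

We call an input $Y$ \emph{eroding} if, for every solution $v$ of \eqref{aver}
in $\DD$ with this input and for each $j$,
\[
\|\rho\star v-v_+\|\le2\eta\hbox{ on }\{0\}\times D_j
\quad\Longrightarrow\quad
\|\rho\star v-v_+\|\le\eta\hbox{ on }[T,2T]\times Q_0~.
\]
Nothing is assumed about $v$ outside $D_j$, and $Q_0$ lies outside $D_j$. The
implication thus says that the state $v_+$ advances.

\begin{Proposition}\label{erode}
For every $n$, if $\sigma$ is small enough, there is an event of probability at
least $1-\sigma^n$ on which both $\sigma W^\circ$ and
$\sigma W^\circ{\bf1}_{t\ge0}$ are eroding.
\end{Proposition}

\begin{proof}
We fix $j$ and construct a subsolution. We work in the moving coordinate
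$\tilde x=x+(Vt-3dL)\nu$, with $y=\tilde x\cdot\nu$. In this coordinate the noise
is $\mathrm{d}\widetilde W(t,\tilde x)=\mathrm{d}W^\circ(t,x)$. Since $W^\circ$ is
homogeneous and white in time, $\widetilde W$ has the same law as $W^\circ$.

\medskip\noindent{\bf Correctors.} Let
$w_1(t)=\int_{-\infty}^te^{(t-t')\LL}\dd\widetilde W(t')$. For $t\ge t'$ its
covariance is
\[
\E\,w_1(t,\tilde x)\otimes w_1(t',\tilde x')=\Re\int S(k)\int_0^\infty
X_k(r+t-t',\tilde x)\otimes\overline{X_k(r,\tilde x')}\dd r\dd k~.
\]
By \eqref{Xk} and \eqref{Sbound}, this and all its space derivatives are
$O((1+t-t')^{-1/2})$. In particular $w_1$ is well defined and smooth in space.
The field
\[
f=\tfrac12F''(U)[w_1,w_1]-G_\nu
\]
has mean zero. By Wick's formula, its covariance and all space derivatives of
its covariance are $O((1+|t-t'|)^{-1})$. Let $\epsilon=\sigma^{1/2}$ and
\[
w_2(t)=\int_0^\infty e^{-\epsilon r}e^{r\LL}f(t-r)\dd r~,\qquad\hbox{so that}\quad
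\partial_tw_2=(\LL-\epsilon)w_2+f~.
\]
We apply the uniform bound for $e^{r\LL}$ on $C_b^n$ to each of the two space
variables of the covariance of $f$. This gives, for every $n$,
\[
\E|\epsilon\nabla^nw_2|^2\le C_n\epsilon^2\int_0^\infty\!\!\int_0^\infty
\frac{e^{-\epsilon(r+r')}}{1+|r-r'|}\dd r\dd r'
\le C_n\epsilon\log\frac1\epsilon\le C_n\sigma^{1/4}~.
\]
The fields $w_1$ and $w_2$ lie in the first and second Wiener chaos, where all
moments are equivalent \cite[Theorem 5.10]{Ja}. We use the Sobolev embedding in
space, and the equations for $w_1$ and $w_2$ in time. It follows that, on any
unit space-time cube, the suprema of $|w_1|+|\nabla w_1|$ and of
$\sigma^{-1/8}\epsilon(|w_2|+|\nabla w_2|)$ have all their moments bounded
uniformly in $\sigma$.

The number of unit cubes involved is polynomial in $1/\sigma$. Therefore,
outside an event whose probability is smaller than any power of $\sigma$, we
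have for $0\le t\le2T$ and $|\tilde x|\le3KL$
\begin{equation}\label{event}
|w_1|+|\nabla w_1|\le\sigma^{-1/10}~,\qquad
\epsilon\bigl(|w_2|+|\nabla w_2|\bigr)\le\sigma^{1/10}~.
\end{equation}
For the same reason we may assume that, in $\DD$, the increments of
$\sigma W^\circ$ over times at most $r_*$ are at most $\delta_*$ in $C^2$. For
both inputs, every solution $v$ then satisfies \eqref{trapped} for
$0\le t\le2T$ and $|x|\le KL$. The rest of the proof is deterministic.

\medskip\noindent{\bf The subsolution.} For a field $w$, define the residual
\[
\RR(w)=\Delta w+F(w)-V\partial_yw-\partial_t\bigl(w-\sigma\widetilde W\bigr)~.
\]
Let $P=\sigma w_1+\sigma^2(w_0+w_2)$. By \eqref{event}, both $P$ and $\nabla P$
are $O(\sigma^{0.9})$, and $P-\sigma w_1=O(\sigma^{1.6})$. We expand $F$ about
$U$. The terms of order $1$ and $\sigma$ cancel, and \eqref{w0} gives
\begin{equation*}
\begin{split}
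\RR(U+P)&=\sigma^2\bigl(\LL w_0+\epsilon w_2-f
+\tfrac12F''(U)[w_1,w_1]-V_1U'\bigr)+O(\sigma^{2.5})\\
&=\sigma^2\delta_0\e+O(\sigma^{2.1})\succeq0~.
\end{split}
\end{equation*}
To make room at time zero we follow \cite{FM}. Set
\[
\theta(t)=8\eta e^{-t/8}~,\qquad\widehat U=U(y+8C_0\theta)~,\qquad
\underline v=\widehat U-\theta\e+P~.
\]
By Lemma~\ref{wall}(ii),
\[
\widehat U''+F(\widehat U-\theta\e)-\partial_t(\widehat U-\theta\e)
\succeq\bigl(\tfrac14\theta\e-C_0\theta\widehat U'\bigr)
+\bigl(C_0\theta\widehat U'-\tfrac18\theta\e\bigr)=\tfrac18\theta\e~.
\]
The difference $\RR(\underline v)-\RR(U+P)$ is equal to the left side of this
inequality plus
\[
F(\widehat U-\theta\e+P)-F(\widehat U-\theta\e)-F(U+P)+F(U)
-V(\widehat U'-U')~,
\]
which is $O(\sigma^{0.9}\theta)$. Hence $\RR(\underline v)\succeq0$. In the fixed
coordinate $x$, this says that
\[
\partial_t(\underline v-\sigma W^\circ)\preceq\Delta\underline v+F(\underline v)~.
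\]

\noindent{\bf Comparison.} Assume that $\|\rho\star v-v_+\|\le2\eta$ on
$\{0\}\times D_j$, and let $R=(K-d)L$. The set $D_j$ contains all $x$ with
$|x|\le R$ and $x\cdot\nu\ge2dL$. At these points, \eqref{trapped} and
$\|P\|\le\eta$ give
\[
v(0)\succeq v_+-3\eta\e\succeq\underline v(0)~.
\]
At the other points with $|x|\le R$ we have $y\le-dL$. Since $L$ is large,
\[
v(0)\succeq-v_+-\eta\e\succeq\underline v(0)~.
\]
Both $v$ and $\underline v$ take values in the ball $\|v\|\le4$. So their
difference $w=\underline v-v$ satisfies $\partial_tw\preceq\Delta w+{\cal M}w$,
where the matrix ${\cal M}$ is cooperative and bounded independently of
$\sigma$. Moreover $w(0)\preceq0$, and $w\preceq8\e$ for $|x|=R$. By the
comparison principle,
\[
w\preceq8\exp\bigl(Ct+\sqrt{1+|x|^2}-R\bigr)\,\e~.
\]
Now $R$ is of order $\sigma^{-4}$ and $T$ is of order $\sigma^{-3}$. Thus
$w\preceq\frac12\eta\e$ for $T\le t\le2T$ and $|x|\le dL$. At these points
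$y\ge-dL+VT-3dL=dL$, so $\underline v\succeq v_+-\frac12\eta\e$. Together with
\eqref{trapped} this gives $\|v-v_+\|\le\eta$ there. The conclusion for
$\rho\star v$ on $Q_0$ follows.
\end{proof}

\section{Two Invariant Measures}\label{two}

We need a version of Toom's theorem in which the admissible error probability
is polynomial in the range of the rule. On $\Z^d\times\Z$ we use the distance
$\max(|i-i'|,|n-n'|)$. Call a pair of random sets $\BB,\EE\subset\Z^d\times\Z$ a
\emph{$(K,\epsilon)$--system} if the following hold.
\begin{itemize}
\item There are independent $\sigma$-algebras $\GG_\p$, $\p\in\Z^d\times\Z$, such
that the event $\{\p\in\EE\}$ has probability at most $\epsilon$ and is
determined by the $\GG_{\p'}$ with $\p'$ within distance $K$ of $\p$.
\item $\BB\subset\Z^d\times\{1,2,\dots\}$.
\item If $(i,n)\in\BB\setminus\EE$, then for each $j$ there is a point
$(i',n-1)\in\BB$ with $|i'-i|\le K$ and $(i'-i)\cdot\nu_j\ge1$.
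\end{itemize}

\begin{Lemma}\label{toom}
There are $M$ and $K_1$, depending only on $d$, such that every
$(K,K^{-M})$--system with $K\ge K_1$ satisfies $\Pp(\p\in\BB)\le\frac1{10}$ for
all $\p$.
\end{Lemma}

The proof is given in Section~\ref{toom-proof}. Set $\epsilon_0=(3K)^{-M}$, with
$K=\lceil\sigma^{-3}\rceil$ as before. We fix $\sigma$ so small that
$3K\ge K_1$, that the $\chi_l$ are supported in the ball of radius $L$, and that
the event in Proposition~\ref{erode} has probability at least
$1-\epsilon_0/10$. Let $\YY$ be the Banach space of inputs on the closure of
$\DD$. By Lusin's theorem there is a compact set $\KK\subset\YY$ of eroding
inputs which contains both $\sigma W^\circ$ and $\sigma W^\circ{\bf1}_{t\ge0}$
with probability at least $1-\epsilon_0/5$.

The next lemma carries erosion over to \eqref{pert}, for which there is no
comparison principle.

\begin{Lemma}\label{transfer}
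For every $C_*$ there is a $\delta>0$ with the following property. Let $v$ solve
\eqref{pert} in $\DD$. Assume that $|\alpha|$, $|\beta'-\beta|$ and
$\mathrm{dist}(Y,\KK)$ are at most $\delta$. Assume also that
$(z_1,z_2-m,z_3-p,f)$ has norm at most $C_*$ in $L^4(\DD)$ and at most $\delta$
in $H^{-1}(\DD)$. Then, for each $j$,
\[
\|\rho\star v-v_+\|\le2\eta+\delta\hbox{ on }\{0\}\times D_j
\quad\Longrightarrow\quad
\|\rho\star v-v_+\|\le\tfrac32\eta\hbox{ on }[T,2T]\times Q_0~.
\]
\end{Lemma}

\begin{proof}
Suppose that there are counterexamples $v^{(n)}$ with $\delta\to0$, all with the
same $j$. Along a subsequence, $Y^{(n)}\to Y\in\KK$, and $(z_1,z_2,z_3,f)$
converges weakly in $L^4$ to $(0,m,p,0)$. By Lemma~\ref{local},
$v^{(n)}-Y^{(n)}$ is locally bounded in $L^2_tH^1_x\cap L^4_{t,x}$. By the
equation, its time derivative is locally bounded in
$L^{4/3}_t(H^{-1}+L^{4/3})$. The Aubin--Lions lemma and interpolation give a
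subsequence $v^{(n)}\to v$ in $L^3_{\rm loc}$. This is enough to pass to the
limit in each term of \eqref{pert}. So $v$ solves \eqref{aver} with input $Y$.

The bound on the time derivative also makes the functions $\rho\star v^{(n)}$
equicontinuous, so they converge locally uniformly to $\rho\star v$. Hence
$\|\rho\star v-v_+\|$ is at most $2\eta$ on $\{0\}\times D_j$, and at least
$\frac32\eta$ somewhere on $[T,2T]\times Q_0$. This is impossible, because $Y$ is
eroding.
\end{proof}

\noindent{\bf The forcing.} Let $g_*=\partial_1g_0$, where $g_0$ is real, smooth
and supported in the unit ball. We normalise it so that
$\int_0^\infty\|e^{r\Delta}g_*\|_2^2\dd r=m$. The integral is finite because
$g_*$ is a derivative. For $0<\ell\le1$ let
$g^\ell(x)=\ell^{-1-d/2}g_*(x/\ell)$. The forcing is
\begin{equation}\label{forcing}
W=\sqrt{p/m}\;g^\ell\star B_7+\sigma W^\circ+W'~,\qquad
W'=\sum_{j=1}^9g'_j\star B_j~,
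\end{equation}
where the $g_j'$ are arbitrary small smooth kernels supported in the ball of
radius $L$. These forcings form an open set. It contains nondegenerate ones:
take $g'_j=0$ for $j\le7$, $g'_9=\ii g'_8$, and $g'_8$ real with positive Fourier
transform. The product of a Gaussian and a positive definite test function is
such a kernel.

Let $u$ solve \eqref{scaled} with $u_0\equiv v_+$. To each $(i,n)$ with $n\ge1$
we attach the box $\DD+((n-1)T,Li)$. Let $t_b=\max(0,(n-2)T)$, let $D'$ be the
ball of radius $2KL+1$ centred at $Li$, and define for $t\ge t_b$
\[
z(t)=\sqrt{p/m}\;Z(t)~,\qquad
Z(t)=\int_{t_b}^te^{(t-t')\Delta}\,g^\ell\star\bigl({\bf1}_{D'}\dd B_7(t')\bigr)~.
\]
Inside the box, $z$ solves the heat equation driven by the first term of
\eqref{forcing}. By \eqref{expand}, $v=u-z$ solves \eqref{pert} there, with
\[
(z_1,z_2,z_3)=(z,|z|^2,z^2)~,\qquad
f=\ii\alpha\Delta z+\lambda z-(1+\ii\beta')|z|^2z~.
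\]
The input $Y$ is the increment of $\sigma W^\circ+W'$ from time $(n-1)T$.

For $n=1$ the box contains negative times. There we set $v=v_+$, $z=0$, $Y=0$,
$(z_1,z_2,z_3)=(0,m,p)$, and
\[
f=\ii(\beta'-\beta)\bigl(N(v_+)+2mv_++p\overline v_+\bigr)~.
\]
Since $F(v_+)=0$ and $v$ is continuous at $t=0$, equation \eqref{pert} holds in
the whole box.

\begin{Lemma}\label{fast}
All moments of $Z(t,x)$ are bounded uniformly in $\ell$. As $\ell\to0$, the
fields $Z$, $Z^2-m$ and $Z^3$, extended by zero for $t<t_b$, tend to zero in
probability in $H^{-1}$ of the box. Moreover $\rho\star Z$ tends to zero
uniformly on the box, in probability.
\end{Lemma}

\begin{proof}
The field $Z$ is real, centred and Gaussian. By scaling,
\[
\E Z(t,x)Z(t,x')=\int_0^{(t-t_b)/\ell^2}\!\!\int_{D'/\ell}
(e^{r\Delta}g_*)\Bigl(\frac x\ell-x''\Bigr)\,
(e^{r\Delta}g_*)\Bigl(\frac{x'}\ell-x''\Bigr)\dd x''\dd r~.
\]
The function $e^{r\Delta}g_*$ is square integrable in time and space. So the
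covariance is bounded by $m$. For $t>t_b$ it tends to $m$ if $x=x'$, and to $0$
otherwise. By Wick's formula and dominated convergence, the integrals of $Z$,
$Z^2-m$ and $Z^3$ against any test function tend to zero in mean square. These
fields are bounded in $L^2$ in mean square, and $L^2$ is compactly embedded in
$H^{-1}$. This gives the convergence in $H^{-1}$.

Finally, $\rho\star Z$ solves the heat equation driven by a Wiener process whose
covariance in $H^k(\R^d)$ has trace
$|D'|\,\|\rho\star g^\ell\|_{H^k}^2=O(\ell^d)$. It\^o's formula and the Burkholder
inequality give $\E\sup_t\|\rho\star Z\|^2_{H^k}=O(\ell^d)$, the supremum being
over the times of the box. We take $k>d/2$.
\end{proof}

\noindent{\bf Proof of Theorem B.} We put $(i,n)$, $n\ge1$, in $\EE$ if, in the
attached box, one of the assumptions of Lemma~\ref{transfer} on
$Y,z_1,z_2,z_3,f$ fails, or if $\sup\|\rho\star z\|>\min(\delta,\eta/2)$. This
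event concerns the noise only. Its probability is the same for all boxes with
$n=1$, and for all boxes with $n\ge2$. We make it at most $\epsilon_0$ by the
following successive choices.
\begin{enumerate}
\item By the moment bounds in Lemma~\ref{fast}, we choose $C_*$ so that the $L^4$
norm, without the term $\ii\alpha\Delta z$, is at most $C_*-1$ with probability
at least $1-\epsilon_0/5$. This holds uniformly in $\ell$ and $|\beta'|\le1$, and
it fixes $\delta$.
\item By Lemma~\ref{fast}, we choose $\ell$ so that the $H^{-1}$ norm for $t>t_b$,
again without $\ii\alpha\Delta z$, is at most $\delta/2$ and the bound on
$\rho\star z$ holds, with probability at least $1-\epsilon_0/5$.
\item We take $|\alpha|$, $|\beta'-\beta|$ and the kernels $g'_j$ small. Then, with
probability at least $1-2\epsilon_0/5$, the increments of $W'$ have norm at most
$\delta$ in $\YY$, and $\ii\alpha\Delta z$ and the value of $f$ at negative times
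use up no more than the remaining margins.
\end{enumerate}
The last fifth of $\epsilon_0$ accounts for the event that the input
$\sigma W^\circ$ is not in $\KK$.

Let $\GG_{(i,n)}$ be generated by the increments of the $B_j$ in
$[nT,(n+1)T]\times Q_i$. These $\sigma$-algebras are independent, and
$\{\p\in\EE\}$ is determined by those within distance $3K$ of $\p$.

Let $\BB$ be the set of $(i,n)$, $n\ge1$, such that $\|\rho\star u-v_+\|>2\eta$
somewhere in $[nT,(n+1)T]\times Q_i$. Suppose that $(i,n)\notin\EE$ and that, for
some $j$, no point $(i',n-1)$ with $|i'-i|\le K$ and $(i'-i)\cdot\nu_j\ge1$
belongs to $\BB$. Then $\|\rho\star u-v_+\|\le2\eta$ on $Li+D_j$ at time
$(n-1)T$. For $n=1$ this holds because $u_0\equiv v_+$. Lemma~\ref{transfer},
applied to $v=u-z$, shows that $(i,n)\notin\BB$. So $(\BB,\EE)$ is a
$(3K,\epsilon_0)$--system, and Lemma~\ref{toom} gives
\[
\Pp\bigl(\|(\rho\star u)(t,0)-v_+\|\le2\eta\bigr)\ge\tfrac9{10}
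\qquad\hbox{for all }t\ge T~.
\]

Let $\mu_+$ be a limit point of the time averages of the law of $u_t$. It is a
homogeneous invariant measure, by Section~\ref{model}. The set
$\{u:\|\int\rho u-v_+\|\le2\eta\}$ is closed in $H$, so its $\mu_+$-measure is at
least $\frac9{10}$. On this set
\[
\Re\!\int\rho\,u\ge\Re v_+-2\eta\ge a_0-O(1/m)-\tfrac14>0~.
\]
The drift is odd and $-W$ has the same law as $W$. Hence the image $\mu_-$ of
$\mu_+$ under $u\mapsto-u$ is also invariant. This proves Theorem~B.
Corollary~C follows from Theorems~A and~B, because changing $A$ amounts to
multiplying the kernels by a constant.\qed

\section{Proof of Lemma~\ref{drift}}\label{drift-proof}

Write $\gamma=k\cdot\nu$. Then
$X_k=e^{\ii k\cdot x-|k|^2t}Z_\gamma(t,y)$, where
\[
Z_\gamma(t)=e^{t{\cal A}}\zeta~,\qquad
{\cal A}=\partial_y^2+2\ii\gamma\partial_y+F'(U)~.
\]
Therefore $\VV(G_\nu)=\int S(k)\,\omega_\nu(k)\dd k$, with
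\[
\omega_\nu(k)=\int_0^\infty e^{-2|k|^2t}\,\Theta(t,k\cdot\nu)\dd t~,\qquad
\Theta(t,\gamma)=\tfrac12\VV\bigl(F''(U)[Z_\gamma,\overline{Z_\gamma}]\bigr)~.
\]
By \eqref{Xk}, $\omega_\nu$ is continuous where $k\cdot\tau\ne0$, and
$|\omega_\nu(k)|\le C(k\cdot\tau)^{-2}$. We have
$Z_\gamma(t,-y)=Z_{-\gamma}(t,y)$. Also $F''(U)$ is odd in $y$, and $\VV$ is
invariant under $y\mapsto-y$. So $\Theta$ is odd in $\gamma$. The main point is to
show that the odd function
\[
\Omega=\omega_{\nu_1}+\omega_{\nu_2}+\omega_{\nu_3}
\]
does not vanish identically.

\medskip\noindent{\bf Expansion for large $k$.} Since $\zeta$ is constant,
${\cal A}\zeta=F'(U)\zeta$. Hence, for $n\ge1$, ${\cal A}^n\zeta$ is a polynomial
in $\gamma$ of degree at most $n-1$, with smooth bounded coefficients. The
leading term of ${\cal A}^4\zeta$ is $(2\ii\gamma)^3D\zeta$, where
$D=\partial_y^3F'(U)$. Conjugating by $e^{\ii\gamma y}$ shows that $e^{t{\cal A}}$
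has norm at most $Ce^{\gamma^2t}$ on $C_b^0$. Taylor's formula then gives
\[
\Theta(t,\gamma)=\sum_{n=0}^4\frac{t^n}{n!}\,\Theta_n(\gamma)
+O\bigl(t^5(1+|\gamma|)^4e^{2\gamma^2t}\bigr)~,
\]
where $\Theta_n$ is an odd polynomial of degree at most $\max(n-1,0)$. So all the
$\Theta_n$ are multiples of $\gamma$, except for a term $J\gamma^3$ in $\Theta_4$.
This term arises only when all four time derivatives fall on the same factor.
With $e_1,e_2$ the standard basis of $\R^2$, so that $\zeta=e_1-\ii e_2$, we get
\[
J=\Re\,\VV\bigl(F''(U)[(2\ii)^3D\zeta,\overline\zeta]\bigr)
=8\,\VV\bigl(F''(U)[De_1,e_2]-F''(U)[De_2,e_1]\bigr)~.
\]
Take $k$ in the $(x_1,x_2)$-plane, at the angle $\pi/12$ from $\nu_1$. Then
\[
|k\cdot\nu_j|\le|k|\cos\frac\pi{12}~,\qquad\sum_jk\cdot\nu_j=0~,\qquad
\sum_j(k\cdot\nu_j)^3=\frac3{4\sqrt2}\,|k|^3~.
\]
The linear terms cancel in the sum over $j$, and we obtain
\begin{equation}\label{Omega}
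\Omega(k)=\frac{3J}{128\sqrt2}\,|k|^{-7}+O\bigl(|k|^{-8}\bigr)~,\qquad
|k|\to\infty~.
\end{equation}

\noindent{\bf The constant $J$.} We return to complex notation, with $e_1=1$ and
$e_2=\ii$. The linear part of $F$ contributes neither to $F''$ nor to $D$. By
Lemma~\ref{wall}, the limit of $J$ as $m\to\infty$ is obtained by replacing $U$
with the real function $U_0$, and $\VV$ with $\VV_0$. We have
\[
N'(U_0)h=U_0^2(2h+\overline h)~,\quad
N''(U_0)[h,1]=2U_0(2h+\overline h)~,\quad
N''(U_0)[h,\ii]=2\ii U_0\overline h~.
\]
Put $\varpi=(U_0^2)'''$. Then $De_1=-3(1+\ii\beta)\varpi$ and
$De_2=(\beta-\ii)\varpi$, so that
\begin{align*}
F''(U_0)[De_1,e_2]&=6\ii(1+\beta^2)\,U_0\varpi~,\\
F''(U_0)[De_2,e_1]&=-2(1+\ii\beta)(3\beta-\ii)\,U_0\varpi~.
\end{align*}
The difference is $4\bigl(2\beta+\ii(1+3\beta^2)\bigr)U_0\varpi$. An integration by
parts gives $\int U_0'U_0\varpi=-\frac12\int((U_0^2)'')^2$. Hence
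\[
\lim_{m\to\infty}J=-16\bigl(2\beta+\kappa(1+3\beta^2)\bigr)\,
\frac{\int((U_0^2)'')^2}{\int(U_0')^2}~.
\]
This is not zero, because $\beta\ne0$ and $\kappa$ has the sign of $\beta$. We fix
$m$ so large that $J\ne0$. Since $\Omega$ is odd, \eqref{Omega} provides a wave
vector $k_0$ with $\Omega(k_0)>0$ and $k_0\cdot\tau_j\ne0$ for all $j$.

\medskip\noindent{\bf The kernels.} Let $\Pi(k)=\prod_j(k\cdot\tau_j)$. This
polynomial is invariant under the rotation by $2\pi/3$ in the $(x_1,x_2)$-plane.
Take a non-zero $\chi_0\in C_c^\infty(\R^d)$ and a small $h>0$. Define
$\chi_1\in C_c^\infty$ by
\[
\widehat\chi_1(k)=\Pi(k)\,\widehat\chi_0\bigl((k-k_0)/h\bigr)~,
\]
and let $\chi_2,\chi_3$ be its images under the rotations by $\pm2\pi/3$. Then
\eqref{Sbound} holds. Since $\omega_\nu(k)$ depends only on $|k|$ and $k\cdot\nu$,
we have for each $j$
\[
\VV(G_{\nu_j})=(2\pi)^{-d}\int\Pi(k)^2\,\Omega(k)\,
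\bigl|\widehat\chi_0\bigl((k-k_0)/h\bigr)\bigr|^2\dd k~.
\]
The function $\Pi^2\Omega$ is polynomially bounded, and it is continuous and
positive at $k_0$. So the integral is positive for small $h$.\qed

\section{Proof of Lemma~\ref{toom}}\label{toom-proof}

We renormalise, in the manner of \cite{GR,BrG}. Let $(\BB,\EE)$ be a
$(K,\epsilon)$--system with $K\ge2$ an integer. Call the points of $\EE$
\emph{errors}, and call a passage from $(i,n)$ to $(i',n-1)$ as in the definition
a \emph{$j$-step}. Set
\[
t_*=10K^2~,\qquad r=14K^3~,\qquad l=30K^3~,\qquad h=4dl~.
\]
A point is \emph{clean} if there is no error within distance $r$ of it. The
\emph{block} $(I,N)$ consists of the $(i,n)$ with $i\in lI+[0,l)^d$ and
$(N-1)h<n\le Nh$. Let $\BB'$ be the set of blocks which contain a clean point of
$\BB$. Let $\EE'$ be the set of blocks for which there are two errors, more than
$2K$ apart, both within distance $3Kh$ of the block.

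We claim that $(\BB',\EE')$ is a $(20dK,K^{C_1}\epsilon^2)$--system, with $C_1$
depending only on $d$. For the new $\sigma$-algebras we take those generated by
the $\GG_\p$ in each block. Errors at distance greater than $2K$ are independent,
so the first condition follows from a union bound. The second is clear.

For the third, let $(I,N)\in\BB'\setminus\EE'$, let $\p=(i,n)$ be a clean point of
$\BB$ in this block, and fix $j$. All errors within distance $3Kh$ of $\p$ lie
within distance $2K$ of a single point $(i_e,n_e)$. Their times are thus in the
slab $|n'-n_e|\le2K$. We construct a chain in $\BB$ which starts at $\p$ and goes
back in time by steps of length at most $K$. All but at most $t_*$ of these steps
will be $j$-steps. We follow the chain for fewer than $2h$ steps, so that only
errors within distance $3Kh$ of $\p$ matter.

If $n<n_e+2K+t_*$, we use $j$-steps only. The points of the chain which lie in the
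slab are within distance $K(4K+t_*)\le r$ of $\p$. They are not errors, because
$\p$ is clean.

Otherwise we use $j$-steps down to the time $n_e+2K+t_*$. From the point reached
we make $t_*$ steps of a single type, for each of the three types. This gives
three points of $\BB$ at time $n_e+2K$, with positions $i_1,i_2,i_3$. Since
$\nu_1+\nu_2+\nu_3=0$, we have
\[
\sum_{k=1}^3(i_k-i_e)\cdot\nu_k\ge3t_*~.
\]
So one of the $i_k$ is at distance at least $10K^2$ from $i_e$. We continue from
it by $j$-steps. While crossing the slab the chain moves by at most $4K^2$, so it
meets no error.

One of the two times $(N-2)h+1$ and $(N-2)h+1+h/3$ differs from $n_e$ by at least
$h/6>r+2K$. The point $(i',n')$ of the chain at that time is clean, so its block
$(I',N-1)$ belongs to $\BB'$. Since $2h/3\le n-n'<2h$,
\[
(i'-i)\cdot\nu_j\ge\tfrac23h-(K+1)t_*\ge\tfrac12h~,\qquad|i'-i|\le2Kh~.
\]
Hence $(I'-I)\cdot\nu_j\ge2d-\sqrt d\ge1$ and $|I'-I|\le8dK+\sqrt d\le20dK$. This
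proves the claim.

Now take $M=\max(2C_1,3d+4)$, $K\ge(20d)^2$ and $\epsilon=K^{-M}$. By induction,
the $k$-th iterate of the construction is a $(K_{(k)},K_{(k)}^{-M})$--system, where
$K_{(k)}=(20d)^kK$. A point of $\BB$ either is not clean or lies in a block of
$\BB'$, and the same alternative holds at every level. At a high enough level the
time coordinate is $1$. A point of $\BB$ with time coordinate $1$ has no
predecessor, so it is an error and is not clean. Therefore
\[
\Pp(\p\in\BB)\le\sum_{k\ge0}\bigl(29K_{(k)}^3\bigr)^{d+1}K_{(k)}^{-M}
\le\frac{C}{K}~,
\]
which is at most $\frac1{10}$ for large $K$.\qed

\end{document}
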